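\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Gm}{{\mathbb G}_m}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\dR}{\mathrm{dR}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sw}{Sw}
\DeclareMathOperator{\DR}{DR}

\begin{document}

\title{On the characteristic cycles of exponential sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

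\begin{abstract}
We show that, in all large characteristics, the $\ell$-adic complex of a
family of exponential sums has the same characteristic cycle and singular
support as the $\cD$-module of the corresponding exponential integrals.
This establishes the comparison proposed by Katz and Laumon at the level of
characteristic cycles, for any number of parameters. We deduce a formula for
the characteristic cycle of a Fourier transform, and find the exact open set
on which it is lisse.
\end{abstract}
\maketitle

Let $g\colon X\to S$ be a morphism of schemes of finite type over $\Z$, with
$S$ smooth, and let $f$ be a function on $X$. For a prime $p$ and a
nontrivial character $\psi$ of $\F_p$, the sums of $\psi(f)$ over the fibers
of $g$ are the Frobenius traces of the complex $Rg_!f^*\cL_\psi$, where
$\cL_\psi$ is the Artin--Schreier sheaf. Over $\C$, the integrals of $e^f$
along the fibers are described by a holonomic complex $g_!e^f$. Both objects
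have characteristic cycles, the first by the work of Beilinson \cite{B} and
Saito \cite{S}. The first cycle measures wild ramification, and its
components need not be Lagrangian. The second measures irregular
singularities, and is always Lagrangian.

The analogy between these two phenomena is due to Deligne (see \cite{DMR}).
Katz and Laumon \cite{KL}, and then Katz \cite{K2}, proposed that the single
$\cD$-module should govern the $\ell$-adic complexes for almost all $p$.
This does not follow by spreading out, because the sheaves $\cL_\psi$ are not
the fibers of a sheaf over $\Z$. It is shown in \cite{KL} that the complexes
are lisse on some dense open set independent of $p$, and in \cite{K3} the
monodromy of one-parameter families is compared with differential Galois
groups. Characteristic cycles have been treated for the fibers of a single
constructible sheaf \cite{HY}, and for Fourier transforms of monodromic
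sheaves \cite{Z}. To our knowledge it has remained open whether the two
cycles above agree, and even whether the first is Lagrangian for large $p$.

We prove that they agree (Theorem \ref{main}), for each perverse cohomology
sheaf, with no hypothesis on $X$, $g$ or $f$. In particular the singular
supports agree. It follows that the singular support of any exponential sum
is Lagrangian once $p$ is large compared to the degrees and the number of
variables (Corollary \ref{lagr}).

We apply this to the Fourier transform of a perverse sheaf coming from
characteristic zero. Its characteristic cycle is the asymptotic cone of the
original one (Theorem \ref{fourier}), which identifies the largest open set
that can be taken in the theorem of Katz and Laumon. Our method gives no
explicit bound for the exceptional primes, and says nothing about what
happens at them.

We fix a prime $\ell$ and an isomorphism $\Ql\cong\C$. Characteristic cycles
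are normalized to be effective on perverse sheaves and on holonomic modules.
The singular support $SS$ of a complex is the union of the supports of the
characteristic cycles of its perverse cohomology sheaves. For the passage
from finite to $\ell$-adic coefficients, see \cite{UYZ}.

\section{Sums with one parameter}

Let $R\subset\C$ be a finitely generated ring containing $1/\ell$. By a
\emph{point} of $R$ we mean a homomorphism $x\colon R\to k$ to an
algebraically closed field of characteristic $p>0$, together with a
nontrivial character $\psi$ of $\F_p$. A statement holds for \emph{almost
all} $x$ if there is a nonzero $b\in R$ such that it holds whenever
$x(b)\neq0$. For $R=\Z[1/\ell]$ this means all large $p$. If $R\subset R'$
are two such rings, almost every point of $R$ extends to $R'$, by Chevalley's
theorem. So in proving such a statement we are free to enlarge $R$.

Let $S$ be a smooth separated $R$-scheme of finite type, let $t$ be the
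coordinate on $\A^1$, and let $\pi\colon S\times\A^1\to S$ be the projection.
Take $K\in D^b_c(S\times\A^1,\Ql)$, with fibers $K_x$ and $K_\C$, and let
$\cM$ be the regular holonomic complex with $\DR(\cM)=K_\C$. Put
\[
E_x(K)=R\pi_!(K_x\otimes\cL_\psi(t)),\qquad
E_{\dR}(K)=\pi_!(\cM\otimes e^t).
\]
The complexes of the introduction are obtained from $K=R(g,f)_!\Ql$.

We write the operations on holonomic complexes in the same way as those on
sheaves, and use $E$ and $\cL$ for either setting. By base change and the
projection formula, $E$ commutes with $u^*$ and $u_!$ for any morphism $u$ of
base schemes. If $h$ is a function on $S$, then
\begin{equation}\label{twist}
E(K)\otimes\cL(h)=E(K^h),
\end{equation}
where $K^h$ is the direct image of $K$ under $(s,t)\mapsto(s,t+h(s))$.

We will use two standard facts. First, after enlarging $R$, the perverse
truncations and cohomology sheaves of $K_\C$ are defined over $R$, and their
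fibers are those of $K_x$ (\cite[\S6]{BBD}, \cite[\S3]{KL}). Second, a lisse
sheaf on the complement of a relative normal crossings divisor in a smooth
$R$-scheme is tame along that divisor in almost all fibers. This is
Abhyankar's lemma, as $R$ has characteristic zero; see \cite[4.7]{K1}.

The first lemma is the usual way of computing the Euler characteristic of an
exponential sum \cite{K1}.

\begin{lemma}\label{point}
If $S=\Spec R$, then $\chi(E_x(K))=\chi(E_{\dR}(K))$ for almost all $x$.
\end{lemma}

\begin{proof}
We may assume that the cohomology sheaves of $K$ are lisse along finitely
many disjoint sections of $\A^1$ and on their complement. Then $K_x$ is tame
and $\cM$ is regular, while $\cL(t)$ has slope $1$ at infinity in both
settings. By the Grothendieck--Ogg--Shafarevich formula and Deligne's index
formula for connections, both numbers equal
$\chi_c(\A^1_\C,K_\C)-\chi((K_\C)_c)$, for a general $c\in\C$.
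\end{proof}

\begin{lemma}\label{exact}
We have ${}^pH^iE(K)=E({}^pH^iK)$ for all $i$, both for $E=E_{\dR}$ and for
$E=E_x$ with almost all $x$.
\end{lemma}

\begin{proof}
Since $\pi$ is affine, $R\pi_!$ is left $t$-exact and $R\pi_*$ is right
$t$-exact. It is therefore enough to show, for every $K$ and almost all $x$,
that these two functors agree on $K_x\otimes\cL_\psi(t)$; we then apply this
to each ${}^pH^iK$. In other words, we must show that the direct image of
$K_x\otimes\cL_\psi(t)$ to $S\times\PP^1$ vanishes along $S\times\{\infty\}$.

By d\'evissage we may assume that $K$ is the extension by zero of a lisse
sheaf on a smooth locally closed subscheme. Resolve its closure in
$S\times\PP^1$ and enlarge $R$. The subscheme becomes $Y\setminus D$, where
$Y$ is smooth over $R$ and proper over $S\times\PP^1$, and $D$ is a relative
normal crossings divisor containing the polar divisor $P$ of $t$. We may
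assume that the multiplicities of $P$ are invertible in $R$. Now work in the
fiber over $x$. Let $\cG$ be the extension by zero of our sheaf to
$Y\setminus P$, and let $j\colon Y\setminus P\to Y$ be the inclusion. By
proper base change, it suffices to show that
\begin{equation}\label{clean}
Rj_*(\cG\otimes\cL_\psi(t))|_P=0 .
\end{equation}

Near a point of $P$ there are \'etale coordinates in which
$D=\{z_1\cdots z_m=0\}$ and $t=z_1^{-a_1}\cdots z_m^{-a_m}$, with $a_i\ge0$
and $p\nmid a_1$. On the strict henselization, a tame sheaf is an iterated
extension of products of Kummer sheaves in $z_1,\dots,z_m$. So we may take
$Y=\A^n$, with $\cG$ the extension by zero of such a product.

Introduce a parameter $\tau\in\Gm$. The Fourier transforms defined with and
without supports coincide over any base \cite[2.4.1]{KL}. Apply this over the
base $Y$ to the direct image of $\cG$ on the graph of $t$. It says that
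$Rj_*(\cG\otimes\cL_\psi(\tau t))$ vanishes on $P\times\Gm$. The \'etale map
\[
(z,u)\mapsto (z',\tau)=\big((uz_1,z_2,\dots,z_n),\,u^{a_1}\big)
\]
pulls $\cG\otimes\cL_\psi(\tau t)$ back to the exterior product of
$\cG\otimes\cL_\psi(t)$ with a Kummer sheaf in $u$. Hence \eqref{clean}
follows by smooth base change.

The same argument applies to $\cD$-modules, with analytic coordinates in
place of \'etale ones and the connections $z^\alpha$ in place of Kummer
sheaves.
\end{proof}

Let $F$ be a perverse sheaf or a holonomic module on $\PP^1$, of generic rank
$r$. Write $\Sw_s(F)$ for its Swan conductor or its irregularity at $s$, and
$F_s$ for its $*$-restriction to $s$. The multiplicity of $T^*_s\PP^1$ in
$CC(F)$ is
\[
a_s(F)=r+\chi(F_s)+\Sw_s(F).
\]
We have
\begin{equation}\label{index}
a_s(F)\ge\Sw_s(F)\ge0,\qquad \sum_s a_s(F)=\chi(\PP^1,F)+2r .
\end{equation}
Let $a(F)$ be the divisor $\sum_s a_s(F)[s]$, and extend $a$ additively to
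complexes.

\begin{prop}\label{curve}
If $S=\PP^1$, then for almost all $x$ the divisor $a(E_x(K))$ is the
reduction of $a(E_{\dR}(K))$.
\end{prop}

\begin{proof}
By Lemma \ref{exact} we may assume that $F_x=E_x(K)$ is perverse and that
$F_{\dR}=E_{\dR}(K)$ is a module. Enlarge $R$ so that the singular points of
$F_{\dR}$ are disjoint sections $s_1,\dots,s_m$.

Apply Lemma \ref{point} to the direct image of $K$ on $\A^1$, and to its
restrictions to the lines $\{s_i\}\times\A^1$. We find that $F_x$ and
$F_{\dR}$ have the same global Euler characteristic, and the same Euler
characteristic at each $s_i$. Next apply it over $R[u]$, with $u\in\C$
transcendental over $R$, to the restriction of $K$ to $\{u\}\times\A^1$. A
nonzero element of $R[u]$ remains nonzero in $k[u]$ for almost all $x$, so
the generic ranks are equal too. By \eqref{index}, the divisors $a(F_x)$ and
$a(F_{\dR})$ have the same degree.

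Fix an integer $N$ greater than this degree, and invert it in $R$. By
\eqref{index}, all slopes of $F_x$ and $F_{\dR}$ are less than $N$. Let $h_i$
be the $N$th power of a coordinate on $U_i=\PP^1\setminus\{s_i\}$. Tensoring
with $\cL(h_i)$ changes no local invariant on $U_i$, and makes every slope at
$s_i$ equal to $N$. Thus in either setting
\[
\Sw_{s_i}(F)=Nr+\chi_c(U_i,F)-\chi_c(U_i,F\otimes\cL(h_i)).
\]
By \eqref{twist} and Lemma \ref{point}, the right side is the same for $F_x$
and $F_{\dR}$, for almost all $x$. So $a_{s_i}(F_x)=a_{s_i}(F_{\dR})$ for
each $i$. These points already account for the whole degree of the effective
divisor $a(F_x)$, so it contains no others.
\end{proof}

\section{The main result}

We keep the notation of the previous section, and let $S$ have any
dimension.

\begin{defn}
Let $Z=\sum m_i[\Lambda_i]$ be a cycle on $T^*S_\C$. Enlarge $R$ so that the
$\Lambda_i$ extend to closed subschemes of the relative cotangent bundle,
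flat over $R$, with distinct and geometrically integral fibers. The
\emph{reduction} of $Z$ at $x$ is $Z_x=\sum m_i[(\Lambda_i)_x]$. Reductions
of closed and open subsets are defined in the same way.
\end{defn}

\begin{thm}\label{main}
Let $K\in D^b_c(S\times\A^1,\Ql)$. For almost all $x$ and all $i$,
\[
CC\big({}^pH^iE_x(K)\big)=CC\big(H^iE_{\dR}(K)\big)_x .
\]
In particular $SS(E_x(K))$ is the reduction of the characteristic variety of
$E_{\dR}(K)$. The largest open set on which $E_x(K)$ is lisse is the
reduction of the largest open set on which the cohomology modules of
$E_{\dR}(K)$ are ${\mathcal O}$-coherent.
\end{thm}

Letting the coefficients of the equations vary, we get a statement purely in
characteristic $p$.

\begin{cor}\label{lagr}
For each $n$ there is an integer $p_0=p_0(n,\ell)$ with the following
property. Let $k$ be algebraically closed of characteristic $p>p_0$. Let
$X\subset\A^n_k$, $g\colon X\to\A^m_k$ and $f\colon X\to\A^1_k$ be given by
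at most $n$ polynomials of degree at most $n$. Then every component of
$SS(Rg_!f^*\cL_\psi)$ is the closure of the conormal bundle of a smooth
subvariety.
\end{cor}

\begin{proof}
These data are parametrized by a scheme of finite type over $\Z[1/\ell]$. Let
$T$ be an integral closed subscheme of it. If $T$ dominates $\Spec\Z$, then
Theorem \ref{main} gives the conclusion on a dense open subset of $T$, since
the characteristic variety of a holonomic module is a union of conormal
varieties. Otherwise $T$ lies over a single prime, which we exclude. Now use
noetherian induction.
\end{proof}

To prove the theorem we recover a characteristic cycle from pencils, as
Beilinson \cite{B} and Saito \cite{S} do in constructing it. What matters for
us is that one family of pencils, that of cubics, works in every
characteristic and for every sheaf.

Work over an algebraically closed field, and let $H$ be the projective space
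of cubic forms on $\PP^n$. For an irreducible closed conical subset
$\Lambda\subset T^*\PP^n$ of dimension $n$, not necessarily Lagrangian, put
\[
\Lambda^\sharp=\{(s,[h])\in\PP^n\times H\mid h(s)=0,\ dh_s\in\Lambda\}.
\]
Since cubics generate $1$-jets, $\Lambda^\sharp$ is irreducible of dimension
$\dim H-1$. Let $\Delta(\Lambda)$ be the direct image of the cycle
$[\Lambda^\sharp]$ in $H$, and extend $\Delta$ linearly to conical
$n$-cycles.

For a line $L\subset H$, let $P_L\subset\PP^n\times L$ be the total space of
the pencil, with projection $\rho\colon P_L\to L$. For a complex $F$ on
$\PP^n$, let $F_L$ be the direct image under $\rho$ of its pullback to $P_L$.

\begin{lemma}\label{pencil}
The map $\Delta$ is injective. If $F$ is a perverse sheaf on $\PP^n$, or a
holonomic module on $\PP^n_\C$, then
\[
a(F_L)=\Delta(CC(F))\cdot L
\]
for all $L$ in a dense open set of lines which depends only on the support
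of $CC(F)$.
\end{lemma}

\begin{proof}
Cubics generate $1$-jets at any two distinct points simultaneously. So for
any $\Lambda_1,\Lambda_2$, possibly equal, the triples $(s_1,s_2,[h])$ with
$s_1\ne s_2$ and $(s_i,[h])\in\Lambda_i^\sharp$ form a set of dimension at
most $\dim H-2$. It follows that $\Lambda^\sharp\to H$ is generically
injective on points, so that $\Delta(\Lambda)$ is a positive multiple of a
prime divisor. It also follows that different $\Lambda$ give different prime
divisors. Hence $\Delta$ is injective.

Let $\Sigma$ be the union of the $\Lambda^\sharp$, for $\Lambda$ a component
of $CC(F)$. For general $L$, the set $\Sigma\cap P_L$ is finite and does not
meet the base locus of the pencil. Away from $\Sigma$, the two projections of
the universal cubic are transversal to $SS(F)$. So $\rho$ is locally acyclic
for the pullback of $F$ outside $\Sigma\cap P_L$.

Near a point $u\in\Sigma\cap P_L$ we can identify $P_L$ with an open subset
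of $\PP^n$, and $\rho$ with a quotient $h_0/h_1$ of two cubics. The Milnor
formula \cite[Theorem 5.9]{S} states that the total dimension of the
vanishing cycles at $u$ is $-(CC(F),d\rho)_u$. By proper base change,
\[
a(F_L)=\sum_{u\in\Sigma\cap P_L}(CC(F),d\rho)_u\,[\rho(u)].
\]
The differential at $s$ of the cubic $h_0-\rho(s)h_1$ is $h_1(s)\,d\rho_s$.
So $(\Lambda,d\rho)_u$ is the intersection multiplicity at $u$ of
$\Lambda^\sharp$ with $\PP^n\times L$, and the projection formula gives the
result.

For a holonomic module, apply the same argument to its analytic de Rham
complex, using Kashiwara's form of the Milnor formula \cite{Ka}. This complex
has the same characteristic cycle as the module, and its formation commutes
with proper direct images and with the pullback to $P_L$, which is
non-characteristic for general $L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{exact} we may assume that $F_x=E_x(K)$ is perverse and that
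$F_{\dR}=E_{\dR}(K)$ is a module. The assertion is local on $S$, so we may
assume that $S$ is closed in $\A^n\subset\PP^n$. Extension by zero to $\PP^n$
is $t$-exact and commutes with $E$. In both settings the characteristic cycle
of the extension, restricted over $\A^n$, is the inverse image of the
original one under $T^*\A^n|_S\to T^*S$. So we may take $S=\PP^n$.

Put $Z=CC(F_{\dR})$, and enlarge $R$ so that the components of $Z$ are
defined over it. For each component $\Lambda$, the map from $\Lambda^\sharp$
to its image is birational over $\C$, and hence in almost all fibers. So
$\Delta(Z)_x=\Delta(Z_x)$ for almost all $x$.

Choose two complex cubics whose coefficients are algebraically independent
over $R$, and let $R'$ be the polynomial ring which these coefficients
generate over $R$. The cubics span a line $L$ to which Lemma \ref{pencil}
applies. Let $K_L$ be the complex on $L\times\A^1$ obtained by pulling $K$
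back to $P_L\times\A^1$ and pushing forward. It is defined over a
localization of $R'$, and
\[
a(E_{\dR}(K_L))=a((F_{\dR})_L)=\Delta(Z)\cdot L .
\]

An extension $x'$ of $x$ to $R'$ is a pair of cubics over $k$. When they span
a line $L'$, we have $E_{x'}(K_L)=(F_x)_{L'}$. By Proposition \ref{curve},
there is a nonzero $b\in R'$ such that
\begin{equation}\label{lines}
a((F_x)_{L'})=\Delta(Z_x)\cdot L'
\end{equation}
whenever $x'(b)\ne0$.

For almost all $x$ the polynomial $b$ has nonzero reduction. Fix such an $x$.
Then \eqref{lines} holds on a dense open set of lines over $k$. On another
dense open set, Lemma \ref{pencil} identifies its left side with
$\Delta(CC(F_x))\cdot L'$. Two divisors which cut the same divisor on a
general line are equal, so $\Delta(CC(F_x))=\Delta(Z_x)$. Since $\Delta$ is
injective, $CC(F_x)=Z_x$.

The remaining assertions follow by taking supports, since a complex is lisse
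exactly where its singular support lies in the zero section.
\end{proof}

\begin{rem}
By \cite{SY}, the relation of having the same wild ramification is preserved
by $Rg_!$ and implies equality of characteristic cycles. So the cycle of the
whole complex $Rg_!f^*\cL_\psi$ does not change if $f^*\cL_\psi$ is twisted
by Kummer sheaves of invertible functions on $X$. Theorem \ref{main} thus
computes it for sums with multiplicative characters as well, and the
exceptional primes do not depend on the characters.
\end{rem}

Some primes must be excluded, even when $X$ and $g$ have good reduction
everywhere. Let $g$ be the inclusion of $\{v\ne0\}$ in the $(u,v)$-plane, and
let $f=u/v^q$ for an odd prime $q$. In characteristic $q$ the singular
support contains the line bundle spanned by $du$ along $\{v=0\}$, which is
not Lagrangian; see \cite{B}.

\section{The Fourier transform}

Theorem \ref{main} reduces the computation of $CC(E_x(K))$ to a problem over
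$\C$, and a theorem of Sabbah turns this into topology. Let $\Psi$ denote the
unshifted nearby cycles of $1/t$ along $S_\C\times\{\infty\}$. Related
formulas for irregular modules are given in \cite{KT}.

\begin{prop}\label{top}
For any algebraically constructible complex $K$ on $S_\C\times\A^1$,
\[
CC(E_{\dR}(K))=CC(R\pi_!K)-CC(\Psi K).
\]
\end{prop}

\begin{proof}
By Kashiwara's index theorem, the characteristic cycle of a holonomic complex
is that of the constructible function given by the Euler characteristics of
the stalks of its analytic de Rham complex. By the proof of Lemma
\ref{exact}, $E_{\dR}(K)$ is the direct image of the meromorphic extension of
$\cM\otimes e^t$ to $S_\C\times\PP^1$. The de Rham complex of this extension
is isomorphic to $K$ where $t$ is finite. Sabbah's theorem \cite{Sab} says
that its Euler characteristic at $(s,\infty)$ is $-\chi((\Psi K)_s)$. Now
integrate over $\PP^1$.
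\end{proof}

Let $V=\A^n_R$, with dual $V^\vee$, and identify both cotangent bundles with
$V\times V^\vee$. Let $A$ be a constructible complex on $V$ with $A_\C$
perverse, and let $\widehat{A}_x$ be the Fourier--Deligne transform of $A_x$.
Put $\Lambda=CC(A_\C)$. Define $\Lambda_\infty$ to be the limit, as
$\lambda\to0$, of the images of the cycle $\Lambda$ under
$(v,\xi)\mapsto(\lambda v,\xi)$. It is conical in each variable separately.

\begin{thm}\label{fourier}
For almost all $x$ we have $CC(\widehat A_x)=(\Lambda_\infty)_x$. Let
$U\subset V_\C^\vee$ be the largest open set over which the support of
$\Lambda$ is finite. Then $U_x$ is exactly the set where $\widehat A_x$ is
lisse, and the rank there is the degree of $\Lambda$ over $V_\C^\vee$.
\end{thm}

The generic rank and the singularities of the Fourier transform of a regular
$\cD$-module are studied by means of the same projection in \cite{IT}.

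\begin{proof}
Let $K$ be the direct image with compact supports of
$A\boxtimes\Ql[n]$ under the map
\[
V\times V^\vee\to V^\vee\times\A^1,\qquad
(v,\xi)\mapsto(\xi,\langle v,\xi\rangle).
\]
Then $E_x(K)=\widehat A_x$, and $E_{\dR}(K)$ is the Fourier transform of the
regular module corresponding to $A_\C$. By Theorem \ref{main} we can work
over $\C$.

Let $A_\lambda$ be the direct image of $A$ under $v\mapsto\lambda v$, and let
$A_\infty$ be the nearby cycles of this family at $\lambda=0$. It is a
monodromic perverse sheaf, and $CC(A_\infty)=\Lambda_\infty$, since
characteristic cycles commute with specialization \cite{G}. Let $\varphi$ be
the function $v\mapsto\chi((A_\infty)_v)$.

Extend the family by zero to the projective completion $\overline V$. Along
the hyperplane at infinity it is the deformation to the normal cone. So its
nearby cycles vanish on that hyperplane, because Verdier specialization
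preserves the restriction to the center \cite{V}.

The hyperplane $\langle v,\xi\rangle=1/\lambda$ for $A$ corresponds to the
hyperplane $\langle v,\xi\rangle=1$ for $A_\lambda$. The closure of
$\{\langle v,\xi\rangle=1\}$ in $\overline V\times V^\vee$ is smooth over
$\overline V$ and proper over $V^\vee$. Nearby cycles commute with smooth
inverse images and proper direct images, so
\[
\chi((\Psi K)_\xi)=(-1)^n\int_{\langle v,\xi\rangle=1}\varphi\,d\chi,
\qquad
\chi((R\pi_!K)_\xi)=(-1)^n\int_V\varphi\,d\chi .
\]
The function $\varphi$ is unchanged if we start from $A_\infty$ instead of
$A$. By Proposition \ref{top}, so is $CC(E_{\dR}(K))$. The Fourier transform
of a monodromic regular holonomic module has the same characteristic cycle as
the module itself \cite{Br}. Hence $CC(E_{\dR}(K))=\Lambda_\infty$.

The support of $\Lambda_\infty$ contains a point $(v,\xi)$ with $v\ne0$ if
and only if the support of $\Lambda$ contains a sequence $(v_i,\xi_i)$ with
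$|v_i|\to\infty$ and $\xi_i\to\xi$. This says that its projection to $V^\vee$
is not proper over any neighborhood of $\xi$. As the projection is affine,
this is equivalent to $\xi\notin U$. Over $U$, the cycle $\Lambda_\infty$ is
the zero section counted with the degree of $\Lambda$.
\end{proof}

\section{Polynomial phases}

Let $f\in\Z[v_1,\dots,v_n]$. For $q$ a power of $p$, consider the sums
\[
\sigma(\xi)=\sum_{v\in\F_q^n}
\psi\big(\mathrm{Tr}_{\F_q/\F_p}(f(v)-\langle v,\xi\rangle)\big),
\qquad \xi\in\F_q^n .
\]
They are the traces of a perverse sheaf $F_p$ on $\A^n$, which up to the sign
of $\xi$ is the Fourier transform of $\cL_\psi(f)[n]$. Deligne
\cite[\S8]{D} showed that $F_p$ is lisse of rank $(d-1)^n$ when $f$ has
degree $d$ prime to $p$ and its leading form is nonsingular. For large $p$ we
can now describe the lisse locus for every $f$.

Let $U\subset\C^n$ be the largest open set over which the gradient map
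$\nabla f\colon\C^n\to\C^n$ is finite, and let $\mu$ be the degree of this
map, taken to be $0$ if it is not dominant. Thus $\xi\in U$ if and only if
$f-\langle\,\cdot\,,\xi\rangle$ is tame in the sense of Broughton
\cite{Bro}.

\begin{cor}
For all large $p$, the sheaf $F_p$ is lisse exactly on the reduction $U_p$ of
$U$, and has rank $\mu$ there. For $\xi\in U_p(\F_q)$ we have
$|\sigma(\xi)|\le\mu\,q^{n/2}$.
\end{cor}

\begin{proof}
Apply Theorem \ref{fourier} to the constant perverse sheaf $A$ on the graph
$\{w=f(v)\}\subset\A^{n+1}$. With dual coordinates $(\eta,\tau)$, its
characteristic cycle is
\[
\Lambda=\{(v,f(v);-\tau\nabla f(v),\tau)\}.
\]
This is finite over a neighborhood of $(-\xi,1)$ if and only if $\xi\in U$,
and its degree is $\mu$. Up to a shift, $F_p$ is the restriction of
$\widehat A_x$ to the hyperplane $\tau=1$. So it is lisse of rank $\mu$ on
$U_p$.

The cycle $\Lambda_\infty$ is Lagrangian and conical in both variables, so
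$\langle v,\eta\rangle+w\tau$ vanishes on it. Hence a nonzero covector
$(v,w)$ in $\Lambda_\infty$ over the hyperplane $\tau=1$ has $v\ne0$. By
conicity, each component meets $\{\tau=1\}$ properly. So the hyperplane is
properly transversal to the singular support, and restriction to it commutes
with characteristic cycles \cite[Theorem 7.6]{S}. It follows that $F_p$ is
not lisse at any point outside $U_p$.

Finally, the Fourier transform preserves purity \cite{KL}. So for
$\xi\in U_p(\F_q)$ the sum is, up to sign, the trace of Frobenius on a space
of dimension $\mu$ and weight $n$.
\end{proof}

For instance, take $f=v_1+v_1^2v_2$, whose leading form is singular. Here
$\nabla f=(1+2v_1v_2,\,v_1^2)$, so $\mu=2$ and $U=\{\xi_2\ne0\}$. This agrees
with a direct calculation: summing over $v_2$ gives
\[
\sigma(\xi)=q\sum_{v_1^2=\xi_2}
\psi\big(\mathrm{Tr}_{\F_q/\F_p}((1-\xi_1)v_1)\big).
\]

\end{document}
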